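\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\hb}{\hbar}
\newcommand{\Nb}{\mathcal N}
\newcommand{\Ob}{\mathcal O}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiter\pair{\langle}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Geometric control for rough boundaries]{The geometric control condition for rough boundaries and their polyhedral approximations}
\author{Claude}
\date{Autonomous unpublished manuscript}

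\begin{document}

\begin{abstract}
We prove the controllability theorem of Bardos, Lebeau and Rauch for the wave equation in $C^{1,\alpha}$ domains, for every $\alpha>0$, and more generally in $C^1$ domains whose normal has modulus of continuity $o(1/\log\log(1/\delta))$. The theorem was known for $C^2$ domains. We show also that the observability estimates hold, with a common constant, in all small Lipschitz perturbations of the domain. In particular, the geometric control condition for a smooth domain gives uniform controllability in the polyhedra that replace it in finite element computations. Both distributed and boundary controls are treated.
\end{abstract}
\maketitle

\section{Introduction}

We study the controllability of the wave equation, from the interior or from the boundary, in domains of low regularity. Let $\Omega\subset\R^n$, $n\ge2$, be a bounded, connected, open set of class $C^1$ with outward unit normal $\nu$. Let $\omega\subset\R^n$ be open and let $T>0$. By the Hilbert Uniqueness Method \cite{Lions}, every state of finite energy can be driven to rest by an $L^2$ source in $(0,T)\times\omega$ if and only if the solutions of
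\begin{align}\label{wave}
\begin{cases}
\Box u=0&\text{in }\R\times\Omega,\\
u=0&\text{on }\R\times\p\Omega,
\end{cases}
\end{align}
satisfy the observability estimate
\begin{align}\label{obs_intro}
E(u)\le C\norm{\p_tu}^2_{L^2((0,T)\times(\omega\cap\Omega))}.
\end{align}
Here $E$ is the energy. In this introduction $\Box=\p_t^2-\Delta$, but all the results are proved for variable coefficients of class $C^1$.

A \emph{generalized ray} is a Lipschitz curve $x(t)$ in $\overline\Omega$ such that
\begin{align}\label{ray_intro}
|\dot x|=1\ \text{a.e.},\qquad \ddot x=-\nu(x)\lambda,
\end{align}
where the \emph{impulse} $\lambda$ is a nonnegative Radon measure carried by $\{t:x(t)\in\p\Omega\}$. This describes both reflection and gliding, and it does not refer to the curvature of $\p\Omega$. The geometric control condition is
\begin{itemize}
\item[(A)] every generalized ray on $(0,T_0)$ meets $\omega$.
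\end{itemize}
For smooth boundaries it follows from the classical condition of \cite{BLR}, see Appendix~\ref{app_rays}. Writing $\varpi$ for the modulus of continuity of $\nu$, our regularity assumption is
\begin{itemize}
\item[(R)] $\displaystyle\liminf_{\delta\to0}\ \varpi(\delta)\log\log(1/\delta)=0$.
\end{itemize}
It holds for all $C^{1,\alpha}$ domains, $\alpha>0$, and for all $C^{1,\mathrm{Dini}}$ domains.

We show that (A) and (R) imply \eqref{obs_intro} for every $T>T_0$. Moreover, there is $\varepsilon>0$ such that \eqref{obs_intro} holds, with one and the same constant, in every domain of the family
\begin{align}\label{def_N}
\Nb_\varepsilon=\{\Phi(\Omega):\ \Phi:\R^n\to\R^n,\ \norm{\Phi-\mathrm{id}}_{W^{1,\infty}}\le\varepsilon\}.
\end{align}
This is Theorem \ref{th_dist}. The domains in $\Nb_\varepsilon$ are merely Lipschitz. They may have edges and corners at all scales, including the scale of the wavelength, and nothing is assumed about their rays.

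For control from the boundary the geometric condition is
\begin{itemize}
\item[(A')] every generalized ray on $(0,T_0)$ satisfies $\lambda(\{t:x(t)\in\omega\})>0$.
\end{itemize}
It replaces the requirement that rays meet $\omega$ at a nondiffractive point. Under (A') and (R) we obtain, again uniformly in $\Nb_\varepsilon$,
\begin{align}\label{obs_intro_bd}
E(u)\le C\norm{\p_\nu u}^2_{L^2((0,T)\times(\omega\cap\p\Omega))},
\end{align}
see Theorem \ref{th_bd}.

The question comes from numerical analysis. A mesh of size $h$ with straight simplices covers a polyhedron $\Omega_h$, whereas the geometric control condition has been available only in domains with a curvature. Burman, Feizmohammadi, M\"unch and Oksanen point out this conflict in \cite[Section 2.2]{BFMO}. There one must either use curved elements, or work in a polyhedron under the more restrictive hypotheses of the multiplier method. The usual polyhedral approximations of a smooth domain belong to $\Nb_{Ch}$. Hence the sharp condition for $\Omega$ gives observability in $\Omega_h$, at all frequencies and uniformly in $h$. The controls of minimal norm in $\Omega_h$ then converge strongly for all data of finite energy, see Corollary \ref{cor_conv}.

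\subsection{Literature}

Bardos, Lebeau and Rauch \cite{BLR} proved that the geometric control condition is sufficient when the boundary and the coefficients are smooth. For its necessity see \cite{BLR,BG}. Burq \cite{Burq97} lowered the regularity to $C^3$ for the boundary and $C^2$ for the coefficients. His proof uses the transport equation for semiclassical measures that G\'erard and Leichtnam \cite{GL} had obtained for eigenfunctions in convex $W^{2,\infty}$ domains. The closest earlier work, and the strongest result known to us, is that of Burq, Dehman and Le Rousseau \cite{BDL1,BDL2}. They treat manifolds with $C^2$ boundary and $C^1$ coefficients, where rays need not be unique. They also prove stability under Lipschitz perturbations of the coefficients, which corresponds to perturbing the domain in $W^{2,\infty}$.

These proofs flatten the boundary. For a $C^{1,\alpha}$ domain this gives H\"older coefficients, and for the domains in $\Nb_\varepsilon$ it gives discontinuous ones. Observability fails in general for such coefficients, as shown by Castro and Zuazua \cite{CZ}.

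Multipliers tolerate less smoothness, see Grisvard \cite{Grisvard} for polygons and polyhedra and \cite{EIMO} for recent results on rough coefficients and interfaces. They do not reach the sharp geometric condition \cite{Miller}. Microlocal methods have been applied to plane domains with corners in \cite{Burq98} and to manifolds with corners in \cite{Vasy}. These works concern a fixed piecewise smooth domain. In $\Omega_h$ the number of diffracting edges tends to infinity.

Our proof does not flatten the boundary. We extend $u$ by zero and multiply the equation by a translate of $u$, in a direction $X$ transversal to $\p\Omega$ and over a few wavelengths. One of the two boundary terms vanishes because of the supports. The Fourier transform of the other, with respect to the length of the translation, can be computed by ellipticity. This gives an identity for the test symbols $(\sigma-X\cdot\xi)^{-1}$, see Lemma \ref{lem_identity}, and these symbols span a dense set. Assumption (R) enters only in Lemma \ref{lem_elliptic}, through a normal family argument in the spirit of Levinson's log log theorem \cite{Levinson}.

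The remaining ingredients are known. The transport equation that we reach has the same form as in \cite{GL,BDL1}. The law \eqref{ray_intro} is that of elastic impacts in nonsmooth mechanics \cite{Schatzman}, and we extract rays by Smirnov's decomposition theorem \cite{Smirnov}. The passage from one frequency band to all frequencies follows \cite{Lebeau,Burq97}, and the final compactness--uniqueness argument follows \cite{BLR}.

\section{Propagation at a rough boundary}\label{sec_prop}

\subsection{Notations}

Let $\kappa$ be a scalar function and $A$ a symmetric matrix valued function on $\R^n$. We assume that both are $C^1$, bounded together with their derivatives, and uniformly positive. We set
\[
\Box=\kappa\p_t^2-\dv A\nabla,\qquad \p_\nu=\nu\cdot A\nabla,\qquad q(x,\xi)=\tfrac12\kappa^{-1}A\xi\cdot\xi.
\]
We write $N=-\nu$ for the inward normal of $\Omega$, and extend it to a continuous vector field on $\R^n$ with compact support. A generalized ray on an open interval consists of a Lipschitz curve $x$ in $\overline\Omega$, a function $\xi$ of locally bounded variation, and a nonnegative Radon measure $\lambda$ carried by $\{t:x(t)\in\p\Omega\}$, such that
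\begin{align}\label{ray}
q(x,\xi)=\tfrac12\ \text{a.e.},\qquad \dot x=\p_\xi q(x,\xi),\qquad \dot\xi=-\p_xq(x,\xi)+N(x)\lambda.
\end{align}
For $\kappa=1$ and $A=I$ this is \eqref{ray_intro}. From now on (A) and (A') refer to \eqref{ray}.

The sets \eqref{def_N} have the following property, since $\p\Omega$ is $C^1$ and a small Lipschitz perturbation of the identity is bi-Lipschitz.
\begin{itemize}
\item[(G)] For $x_0\in\p\Omega$ and $L>0$ there are a ball centred at $x_0$ and $\varepsilon>0$ such that, in this ball, each $\Omega'\in\Nb_\varepsilon$ is the region above the graph of an $L$-Lipschitz function, the vertical direction being $N(x_0)$.
\end{itemize}
Thus for small $\varepsilon$ the domains $\Omega'\in\Nb_\varepsilon$ are uniformly Lipschitz. We consider only such $\varepsilon$, and the constants implicit in $\lesssim$ never depend on $\Omega'$.

A \emph{wave} in $\Omega'$ is a complex valued function $u\in C(\R;H^1_0(\Omega'))\cap C^1(\R;L^2(\Omega'))$ that satisfies $\Box u=0$ in $\R\times\Omega'$. Its energy is
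\[
E(u)=\int_{\Omega'}\kappa|\p_tu|^2+A\nabla u\cdot\nabla\bar u\,dx.
\]
A wave is a sum of terms $e^{ikt}\varphi(x)$, where $\varphi$ is a Dirichlet eigenfunction of $-\kappa^{-1}\dv A\nabla$ with eigenvalue $k^2$. The numbers $k\in\R$ that occur are its \emph{frequencies}. Waves are always extended by zero to $\R^{1+n}$. By Lemma \ref{lem_hidden} in Appendix \ref{app_cont}, the extension satisfies
\begin{align}\label{hidden}
\Box u=\p_\nu u\,dS,\qquad \norm{\p_\nu u}^2_{L^2((t,t+1)\times\p\Omega')}\lesssim E(u)\quad\text{for all }t\in\R,
\end{align}
where $dS$ is the surface measure on $\R\times\p\Omega'$.

We write $z=(t,x)$, $\zeta=(\tau,\xi)$, $D=-i\nabla_z$ and
\[
Q=\operatorname{diag}(-\kappa,A),\qquad p(z,\zeta)=Q\zeta\cdot\zeta,\qquad H_p=\p_\zeta p\cdot\p_z-\p_zp\cdot\p_\zeta.
\]
Vectors of $\R^n$ are viewed also as vectors of $\R^{1+n}$ with vanishing time component. Over $\Gamma=\R\times\p\Omega$ we decompose $\zeta=\zeta'+\rho N$, where $\rho\in\R$, $\zeta'=(\tau,\xi')$ and $A\xi'\cdot N=0$. Then
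\begin{align}\label{factor}
p(z,\zeta)=c\,(\rho^2-\ell^2),\qquad c=AN\cdot N,\qquad \ell^2=-c^{-1}p(z,\zeta').
\end{align}
The \emph{elliptic region} is the set of $(z,\zeta')$ where $\ell^2<0$. There $\ell$ is imaginary, and elsewhere we take $\ell\ge0$.

\subsection{Semiclassical measures}\label{sec_measures}

In the rest of Section \ref{sec_prop} we fix sequences $\varepsilon_j\to0$ and $\hb_j\to0$, with no relation between them, domains $\Omega_j\in\Nb_{\varepsilon_j}$, and waves $u_j$ in $\Omega_j$ such that
\begin{align}\label{band}
\hb_j^2E(u_j)=1,\qquad\text{the frequencies of $u_j$ lie in }\hb_j^{-1}[-2,-\tfrac12].
\end{align}
We mostly omit the index $j$, and pass to subsequences freely. Put
\[
\Gamma_j=\R\times\p\Omega_j,\qquad P=\hb^2\Box=\hb D\cdot Q\hb D,\qquad g=\hb\p_\nu u,\qquad G=g\,dS,
\]
so that $Pu=\hb G$. With $\pair{\cdot}=(1+|\cdot|^2)^{1/2}$ we define the norms
\[
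\norm w_s=\norm{\pair t^{-1}\pair{\hb D_x}^sw}_{L^2(\R^{1+n})},\qquad
\norm w_\p=\norm{\pair t^{-1}w}_{L^2(\Gamma_j)}.
\]
The trace inequality for uniformly Lipschitz domains reads
\begin{align}\label{trace}
\hb\norm w_\p^2\lesssim\norm w_0\norm w_1.
\end{align}
By \eqref{band}, \eqref{hidden} and \eqref{trace}, for each fixed $k\ge0$,
\begin{align}\label{apriori}
\norm{(\hb D_t)^ku}_1+\norm g_\p+\hb^{1/2}\norm G_{-1}\lesssim1.
\end{align}
We fix $\beta\in C_0^\infty(\R^n)$ equal to one on the unit ball.

\begin{lemma}\label{lem_high}
For all large $R$ the function $v_R=(1-\beta(\hb D_x/R))u$ satisfies
\[
\norm{v_R}_1+R\norm{v_R}_0\lesssim\hb^{1/2},
\]
uniformly in $R$ and $j$.
\end{lemma}
\begin{proof}
The commutator of $\beta(\hb D_x/R)$ with a Lipschitz function has norm $O(\hb)$ on $L^2(\R^n)$. Hence \eqref{apriori} gives $\norm{Pv_R}_{-1}\lesssim\hb^{1/2}$. By \eqref{band}, $(\hb D_t)^2$ acts on $v_R$ as a convolution in time with a rescaled Schwartz function, so $\norm{(\hb D_t)^2v_R}_0\lesssim\norm{v_R}_0$. We pair $Pv_R$ with $v_R$ at each time and integrate with the weight $\pair t^{-2}$. This gives
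\[
\norm{v_R}_1^2\lesssim\hb^{1/2}\norm{v_R}_1+\norm{v_R}_0^2.
\]
The last term is absorbed, because $R\norm{v_R}_0\le\norm{v_R}_1$.
\end{proof}

By a \emph{symbol} we mean a compactly supported function $b(z,\zeta)$ that is continuous together with all its derivatives in $\zeta$. Its left quantization $\Op(b)$ has the kernel
\[
(2\pi\hb)^{-1-n}\int e^{i(z-\tilde z)\cdot\zeta/\hb}\,b(z,\zeta)\,d\zeta,
\]
which is $O(\hb^{-1-n}\pair{(z-\tilde z)/\hb}^{-k})$ for every $k$. The area of $\Gamma_j$ in a ball of radius $R$ is $O(R^n)$. By Schur's test, any operator $B$ whose kernel obeys the above bounds satisfies
\begin{align}\label{schur}
\norm{Bw}_0+\hb^{1/2}\norm{Bw}_\p\lesssim\norm w_0,\qquad
\hb^{1/2}\norm{B(f\,dS)}_0+\hb\norm{B(f\,dS)}_\p\lesssim\norm f_\p.
\end{align}

The sequences $u$ and $\hb^{1/2}\pair{\hb D_x}^{-1}G$ are bounded in $\norm\cdot_0$, so they have semiclassical measures, see \cite{GL} or \cite[Chapter 5]{Zworski}. We denote the first measure by $\mu$, and the second one multiplied by $\pair\xi^2$ by $\eta$. These are nonnegative Radon measures, and
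\begin{align}\label{def_measures}
\int(\Op(b)u)\,\bar u\,dz\to\int b\,d\mu,\qquad
\hb\int(\Op(b)G)\,\bar g\,dS\to\int b\,d\eta.
\end{align}
The convergence extends from smooth symbols to all symbols by \eqref{schur}. Both measures are supported in $-2\le\tau\le-\frac12$. The measure $\mu$ lies over $\R\times\overline\Omega$, the measure $\eta$ lies over $\Gamma$, and $\pair\xi^{-2}\eta$ is finite over bounded time intervals.

Lemma \ref{lem_high} and \eqref{band} show that $u$ and $\hb Du$ lose no mass to infinite $\zeta$. Therefore
\begin{align}\label{corr}
\int\chi(z)\,(\hb D)^\alpha u(z+\hb y)\,\overline{(\hb D)^{\alpha'}u(z)}\,dz\to\int\chi\,\zeta^{\alpha+\alpha'}e^{iy\cdot\zeta}\,d\mu
\end{align}
for continuous $\chi$ with compact support, $y\in\R^{1+n}$ and $|\alpha|,|\alpha'|\le1$. As the frequencies of $u$ have one sign, half of its energy is kinetic at each time. Thus
\begin{align}\label{mass}
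\int\theta(t)\,\kappa\tau^2\,d\mu=\frac12\int\theta\,dt,\qquad\theta\in C_0^\infty(\R).
\end{align}

\begin{lemma}\label{lem_param}
The measure $\mu$ is supported in $\{p=0\}$. If a symbol $b$ is supported in $\{p\ne0\}$, then
\[
\int(\Op(b)u)\,\bar g\,dS\to\int\frac bp\,d\eta.
\]
\end{lemma}
\begin{proof}
To evaluate $\Op(b/p)Pu$ at $z$, we write $Q(\tilde z)=Q(z)+(Q(\tilde z)-Q(z))$. The first term gives $\Op(b)u(z)$. In the second we integrate by parts once and use $|Q(\tilde z)-Q(z)|\lesssim|z-\tilde z|$. It follows that
\[
\Op(b)u=\hb\Op(b/p)G+\hb B(\hb Du),
\]
where $B$ satisfies \eqref{schur}. Hence $\norm{\Op(b)u}_0\lesssim\hb^{1/2}$, which gives the first claim. The second follows from \eqref{def_measures}, since $\norm{\hb B(\hb Du)}_\p\lesssim\hb^{1/2}$.
\end{proof}

\begin{lemma}\label{lem_product}
There is a nonnegative Radon measure $\mu^\p$ in the variables $(z,\zeta')$ such that
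\[
d\eta=\frac c{2\pi}\,d\mu^\p(z,\zeta')\,d\rho.
\]
The measure $\pair{\xi'}^{-1}\mu^\p$ is finite over bounded time intervals.
\end{lemma}
\begin{proof}
The kernel of $\Op(N\cdot\p_\xi b)$ is that of $\Op(b)$ multiplied by $-iN(x)\cdot(x-\tilde x)/\hb$. Let $L>0$. By (G) and compactness of $\p\Omega$ there is $\delta>0$ such that, for large $j$,
\[
|N(x)\cdot(x-\tilde x)|\le L|x-\tilde x|\quad\text{if }x,\tilde x\in\p\Omega_j\text{ and }|x-\tilde x|\le\delta.
\]
The part of the kernel where $|x-\tilde x|>\delta$ contributes $O(\hb)$. So Schur's test on $\Gamma_j$ gives $|\int N\cdot\p_\xi b\,d\eta|\le C_bL$. As $L$ is arbitrary, $\p_\rho\eta=0$, and $\eta$ has the claimed form. Integrating $\pair\xi^{-2}\eta$ in $\rho$ gives the last assertion.
\end{proof}

\subsection{Transversal translations}

Let $\chi\in C_0^\infty(\R^{1+n})$ be real valued and let $X\in\R^n$. We call $(\chi,X)$ \emph{admissible} if $X\cdot N>0$ on $\Gamma\cap\supp\chi$. We set
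\[
w_\pm=X\cdot\xi'\pm\ell\,X\cdot N,
\]
and choose $\sigma_0$ so that $|X\cdot\xi|<\sigma_0$ whenever $p=0$ and $|\tau|\le3$. On the support of $\mu^\p$, over $\supp\chi$, the numbers $w_\pm$ are nonreal in the elliptic region and lie in $(-\sigma_0,\sigma_0)$ outside it.

\begin{lemma}\label{lem_identity}
Let $(\chi,X)$ be admissible and let $r\in\R$. Then for real $\sigma$ with $|\sigma|>\sigma_0$,
\begin{align}\label{identity}
-\int H_p\Big(\frac{\chi e^{ir\tau}}{\sigma-X\cdot\xi}\Big)\,d\mu
=\int\frac{\chi e^{ir\tau}\,X\cdot N}{(\sigma-w_+)(\sigma-w_-)}\,d\mu^\p.
\end{align}
\end{lemma}
\begin{proof}
For $s\in\R$ we write $y=(r,sX)$, $v(z)=u(z+\hb y)$, $Q_y(z)=Q(z+\hb y)$ and
\[
K_j(s)=\int_{\Gamma_j}\chi v\,\bar g\,dS.
\]
We will compute the Fourier transform of the limit of $K_j$ in two ways.

By (G) and admissibility there is $s_0>0$ with the following property for large $j$. If $x\in\p\Omega_j$ is within distance $s_0|X|$ of the spatial projection of $\supp\chi$, then $x-sX\notin\overline{\Omega_j}$ for $0<s\le s_0$. As $u$ vanishes on $\Gamma_j$ and outside $\R\times\Omega_j$, we have
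\begin{align}\label{support}
K_j(s)=0\ \ \text{if }-s_0\le\hb s\le0,\qquad
(\chi u)(\cdot-\hb y)|_{\Gamma_j}=0\ \ \text{if }0\le\hb s\le s_0.
\end{align}
Let $0\le\hb s\le s_0$. We test the equation $Pu=\hb G$ with $\chi v$, and its translate by $\hb y$ with $\chi u$. Both test functions are in $H^1(\R^{1+n})$, and we get
\begin{align*}
\int Q\,\hb D(\chi v)\cdot\overline{\hb Du}\,dz&=\hb K_j(s),\\
\int Q_y\,\hb Dv\cdot\overline{\hb D(\chi u)}\,dz&=\hb\int_{\Gamma_j}g\,\overline{(\chi u)(\cdot-\hb y)}\,dS=0.
\end{align*}
Subtracting and dividing by $\hb$ gives
\[
K_j(s)=-\int\chi\,\frac{Q_y-Q}\hb\,\hb Dv\cdot\overline{\hb Du}\,dz
-i\int\big(v\,Q\,\overline{\hb Du}+\bar u\,Q_y\,\hb Dv\big)\cdot\nabla_z\chi\,dz.
\]
Hence $|K_j(s)|\lesssim1+|s|$ for $\hb|s|\le s_0$. The same bound holds for $\hb|s|>s_0$, because \eqref{trace} gives $|K_j(s)|\lesssim\hb^{-1/2}$ for all $s$. Since $Q$ is $C^1$, it follows from \eqref{corr} and \eqref{support} that $K_j$ converges pointwise, and thus as a tempered distribution, to
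\[
K(s)=-i\,1_{s\ge0}\int H_p\big(\chi e^{ir\tau+isX\cdot\xi}\big)\,d\mu.
\]
For $\im\sigma<0$ the integral $\widehat K(\sigma)=\int e^{-is\sigma}K(s)\,ds$ equals the left-hand side of \eqref{identity}. That expression is holomorphic outside $[-\sigma_0,\sigma_0]$, so it represents the distribution $\widehat K$ for real $|\sigma|>\sigma_0$.

Now let $\psi\in C_0^\infty(\R\setminus[-\sigma_0,\sigma_0])$. By Fourier inversion,
\begin{align}\label{second_way}
\frac1{2\pi}\int\widehat\psi(s)K_j(s)\,ds=\int_{\Gamma_j}\chi\,\big(e^{ir\hb D_t}\psi(X\cdot\hb D_x)u\big)\,\bar g\,dS.
\end{align}
The left-hand side tends to $(2\pi)^{-1}\int\psi\widehat K\,d\sigma$. On the right we split $u=\beta(\hb D_x/R)u+v_R$. The operator $e^{ir\hb D_t}\psi(X\cdot\hb D_x)$ is uniformly bounded for $\norm\cdot_0$ and $\norm\cdot_1$. So $v_R$ contributes $O(R^{-1/2})$, by Lemma \ref{lem_high} and \eqref{trace}. To the other part we apply Lemma \ref{lem_param} with
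\[
b=\chi e^{ir\tau}\psi(X\cdot\xi)\beta(\xi/R)\beta_0(\tau),
\]
where $\beta_0\in C_0^\infty(-3,0)$ equals one on $[-2,-\frac12]$. This symbol is supported in $\{p\ne0\}$ by the choice of $\sigma_0$, and $|b/p|\lesssim\pair\xi^{-2}$ uniformly in $R$. Letting $j\to\infty$ and then $R\to\infty$ in \eqref{second_way}, and using Lemma \ref{lem_product} and \eqref{factor}, we obtain
\[
\int\psi\widehat K\,d\sigma=\iint\chi e^{ir\tau}\,\frac{\psi(X\cdot\xi'+\rho X\cdot N)}{\rho^2-\ell^2}\,d\rho\,d\mu^\p.
\]
We substitute $\sigma=X\cdot\xi'+\rho X\cdot N$. As $\psi$ is arbitrary, \eqref{identity} holds in the sense of distributions. Both sides are continuous in $\sigma$, since $|\im w_\pm|\gtrsim|\xi'|$ for large $\xi'$.
\end{proof}

\subsection{The elliptic region}

So far we have used only that $\Omega$ is $C^1$. For smooth boundaries the next lemma is a consequence of elliptic regularity. Here we deduce it from the fact that the left-hand side of \eqref{identity} has no singularities off the real axis.

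\begin{lemma}\label{lem_elliptic}
Suppose that (R) holds. Then $\mu^\p$ vanishes in the elliptic region.
\end{lemma}
\begin{proof}
Fix a nonnegative $\theta\in C_0^\infty(\R)$. We let $\delta\to0$ along a sequence for which $\epsilon=\varpi(\delta)+\delta$ satisfies
\begin{align}\label{loglog}
\epsilon\log\log(1/\delta)\to0.
\end{align}
Choose points $x_k\in\p\Omega$ and nonnegative $\chi_k\in C_0^\infty(B(x_k,\delta))$ such that $\sum_k\chi_k\le1$, with equality on $\p\Omega$, and $\sum_k|\nabla\chi_k|\lesssim\delta^{-1}$. Put $X_k=A(x_k)N(x_k)$. Then
\begin{align}\label{almost_normal}
|X_k\cdot\xi'|\lesssim\epsilon|\xi'|,\qquad|X_k\cdot N-c|\lesssim\epsilon\qquad\text{over }\p\Omega\cap\supp\chi_k.
\end{align}
In particular, $(\theta(t)\chi_k(x),X_k)$ is admissible for small $\delta$. We sum \eqref{identity} over these pairs, with $r=0$ and a common $\sigma_0$, and call the two sides $F_\delta(\sigma)$ and $R_\delta(\sigma)$.

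The function $F_\delta$ is holomorphic outside $[-\sigma_0,\sigma_0]$, and
\begin{align}\label{crude}
|F_\delta|\lesssim\delta^{-1}\quad\text{on compact subsets of }\{\im\sigma>0\}.
\end{align}
In the elliptic region $|\xi'|\lesssim1+|\im w_\pm|$. By \eqref{almost_normal} the nonreal poles therefore satisfy $|\re w_\pm|\le C_0\epsilon(1+|\im w_\pm|)$. Hence $R_\delta$ is holomorphic in the two connected sets
\[
\{\pm\re\sigma>C_0\epsilon(1+|\im\sigma|)\}\setminus[-\sigma_0,\sigma_0],
\]
and it coincides there with $F_\delta$ by Lemma \ref{lem_identity}.

We claim that $F_\delta$ is locally bounded in the upper half plane, uniformly in $\delta$. Fix $0<a<b$, and let constants depend on $a$ and $b$. Consider $\sigma$ with $|\re\sigma|\le b$ and $a/2\le\im\sigma\le2b$. A real pole is at distance at least $a/2$ from $\sigma$. For large $\xi'$ we have $|\sigma-w_\pm|\gtrsim|\xi'|$. All the remaining poles have real part $O(\epsilon)$. Using Lemma \ref{lem_product}, we find $C_1$ such that
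\begin{align}\label{off_strip}
|F_\delta(\sigma)|=|R_\delta(\sigma)|\lesssim|\re\sigma|^{-2}\quad\text{if }|\re\sigma|\ge C_1\epsilon.
\end{align}
Consider next the thin rectangle $|\re\sigma|<C_1\epsilon$, $a/2<\im\sigma<2b$. Seen from a point with $a\le\im\sigma\le b$, its two short sides have harmonic measure at most $Ce^{-c_1/\epsilon}$ for some $c_1>0$. We apply the maximum principle to $\log|F_\delta|$, with \eqref{off_strip} on the long sides and \eqref{crude} on the short ones. At such a point this gives
\[
\log|F_\delta(\sigma)|\le\log(C\epsilon^{-2})+Ce^{-c_1/\epsilon}\log(C/\delta).
\]
The last term tends to zero by \eqref{loglog}. Thus $|F_\delta(\sigma)|\lesssim|\re\sigma|^{-2}$ in the whole set $|\re\sigma|\le b$, $a\le\im\sigma\le b$. The logarithm of this majorant is integrable, and the claim follows from the mean value inequality for the subharmonic function $\log|F_\delta|$.

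By Montel's theorem a subsequence of $F_\delta$ converges to a function $F$ that is holomorphic in the upper half plane. Off the imaginary axis, \eqref{almost_normal} and dominated convergence give
\[
F(\sigma)=\lim R_\delta(\sigma)=\int\frac{\theta c}{\sigma^2-c^2\ell^2}\,d\mu^\p=\int_\R\frac{dm_\theta(s)}{\sigma^2-s},
\]
where $m_\theta$ is the image of $\theta c\,\mu^\p$ under $c^2\ell^2$. Note that $\int\pair s^{-1}dm_\theta<\infty$. The map $\sigma\mapsto\sigma^2$ takes the upper half plane conformally onto $\mathbb C\setminus[0,\infty)$. So the Stieltjes transform of the nonnegative measure $m_\theta$ has no jump across $(-\infty,0)$. By the Stieltjes inversion formula $m_\theta((-\infty,0))=0$, and $\theta$ was arbitrary.
\end{proof}

\subsection{Transport along generalized rays}

Under (R) we now know that $\ell$ is real and $\zeta'$ is bounded on the support of $\mu^\p$. We spread $\mu^\p$ uniformly over the segment joining the incoming and outgoing covectors $\zeta'\mp\ell N$. That is, we define a nonnegative measure $m$ by
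\[
\int f\,dm=\frac12\int\!\!\int_{-1}^1f(z,\zeta'+s\ell N)\,ds\,d\mu^\p.
\]
Let $S$ and $S^\p$ be the projections to $\R^{1+n}$ of the supports of $\mu$ and $\mu^\p$. These are closed sets.

\begin{theorem}\label{th_prop}
Suppose that (R) holds. Then for every compactly supported $C^1$ function $a(z,\zeta)$,
\begin{align}\label{transport}
\int H_pa\,d\mu+\int N\cdot\p_\xi a\,dm=0.
\end{align}
Moreover, on every bounded open interval $I$ there is a generalized ray such that $(t,x(t))\in S$ for all $t\in I$, and $(t,x(t))\in S^\p$ for $\lambda$-almost all $t\in I$.
\end{theorem}
\begin{proof}
Since
\[
\frac12\int_{-1}^1\frac{ds}{(\sigma-X\cdot\xi'-s\ell X\cdot N)^2}=\frac1{(\sigma-w_+)(\sigma-w_-)},
\]
Lemma \ref{lem_identity} says that \eqref{transport} holds for $a=\chi e^{ir\tau}(\sigma-X\cdot\xi)^{-1}$. No cutoff in $\zeta$ is needed, as $\zeta$ is bounded on the supports of $\mu$ and $m$. Expanding in powers of $r$ and $1/\sigma$, we get \eqref{transport} for $a=\chi\tau^l(X\cdot\xi)^k$. If the support of $\chi$ is small, the vectors $X$ for which $(\chi,X)$ is admissible form a nonempty open set. The corresponding powers $(X\cdot\xi)^k$ span the homogeneous polynomials of degree $k$. A partition of unity and polynomial approximation in $C^1$ give \eqref{transport} in general.

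Equation \eqref{transport} means that the vector valued measure
\[
J=H_p\,\mu+(N\cdot\p_\xi)\,m
\]
on $\R^{2+2n}$ is divergence free. Its $t$-component is $2\kappa|\tau|\mu$, and its total variation is comparable to $\mu+m$. Take $\theta\in C_0^\infty(\R)$ that equals one near $\overline I$, is nondecreasing to the left of $I$ and is nonincreasing to the right. Then $V=\theta(t)J$ is a finite measure, and $\dv V=2\theta'\kappa|\tau|\mu$. This divergence is nonzero by \eqref{mass}. Its positive part lies to the left of $I$ and its negative part to the right.

We use Smirnov's theorem \cite[Theorem C]{Smirnov}. For a simple oriented curve $\gamma$ of finite length, let $[\gamma]$ be the unit tangent of $\gamma$ times arc length. The theorem states that if $V$ and $\dv V$ are finite measures, then there are a divergence free measure $V_0$ and a nonnegative measure $\pi$ on such curves with
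\[
V=V_0+\int[\gamma]\,d\pi,\qquad|V|=|V_0|+\int|[\gamma]|\,d\pi,\qquad|\dv V|=\int|\dv[\gamma]|\,d\pi.
\]
Here $\pi\ne0$ because $\dv V\ne0$. As there is no cancellation, $\pi$-almost every curve starts to the left of $I$, ends to the right of $I$, and is tangent to $dV/d|V|$ at almost all of its points. It also has zero length in any prescribed $|V|$-null set. Hence there is a curve $\gamma(s)=(z(s),\zeta(s))$ crossing $I$ such that
\[
\gamma'=\alpha_0H_p+\alpha_1N\cdot\p_\xi\quad\text{a.e.},
\]
with bounded measurable $\alpha_0,\alpha_1\ge0$, where $\gamma(s)\in\supp\mu$ if $\alpha_0(s)>0$, and $\gamma(s)\in\supp m$ if $\alpha_1(s)>0$.

Along $\gamma$ the variable $\tau<0$ is constant and $dt=2\kappa|\tau|\alpha_0\,ds$. Thus $x$ is a Lipschitz function of $t$. Apart from countably many times, $\xi/|\tau|$ is a well defined function of $t$, and it has bounded variation. For almost every $t$ the curve is in $\supp\mu\subset\{p=0\}$, so $(t,x(t))\in S$ for every $t\in I$ by continuity. Since $p=\kappa(2q-\tau^2)$, on $\{p=0\}$ we have
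\[
H_p=2\kappa\big(|\tau|\p_t+\p_\xi q\cdot\p_x-\p_xq\cdot\p_\xi\big).
\]
Let $\lambda$ be the image of $|\tau|^{-1}\alpha_1\,ds$ under $s\mapsto t(s)$. It is carried by the times where $(t,x(t))\in S^\p\subset\Gamma$. By the homogeneity of $q$, the triple $(x,\xi/|\tau|,\lambda)$ satisfies \eqref{ray}.
\end{proof}

\section{Distributed control}

\subsection{Observability}

For a wave $u$ in $\Omega'$ we write $\Ob u=1_\omega\p_tu$, and $\norm{\Ob u}_I$ for its norm in $L^2(I\times\Omega')$. The operator $\Ob$ commutes with translations in time, and
\begin{align}\label{admissible}
\norm{\Ob u}_{(t,t+1)}^2\lesssim E(u),\qquad t\in\R.
\end{align}

\begin{lemma}\label{lem_band}
Suppose that (A) and (R) hold, and let $I$ be an open interval of length $T_0$. There are $\varepsilon,\hb_0,C>0$ such that
\[
E(u)\le C\norm{\Ob u}_I^2
\]
whenever $\Omega'\in\Nb_\varepsilon$, $0<\hb\le\hb_0$, and $u$ is a wave in $\Omega'$ whose frequencies all lie in $\hb^{-1}[\frac12,2]$ or all lie in $\hb^{-1}[-2,-\frac12]$.
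\end{lemma}
\begin{proof}
Complex conjugation reduces the claim to negative frequencies. If it fails, there is a sequence as in Section \ref{sec_measures} with $\hb_j\norm{\Ob u_j}_I\to0$. By \eqref{corr}, $\tau^2\mu$ vanishes over the open set $I\times\omega$, which is therefore disjoint from $S$. The ray given by Theorem \ref{th_prop} contradicts (A).
\end{proof}

\begin{lemma}\label{lem_relaxed}
Suppose that (A) and (R) hold, and let $T>T_0$. There is $\varepsilon>0$ such that all waves in all domains $\Omega'\in\Nb_\varepsilon$ satisfy
\begin{align}\label{relaxed}
E(u)\lesssim\norm{\Ob u}^2_{(0,T)}+\norm u^2_{L^2((0,T)\times\Omega')}.
\end{align}
\end{lemma}
\begin{proof}
Let $I$ have length $T_0$ and closure in $(0,T)$. Take a real $\psi\in C_0^\infty(\frac12,2)$ such that $\sum_{k\in\mathbb Z}\psi(2^{-k}\tau)^2=1$ for $\tau>0$, and write $\psi_k^\pm=\psi(\pm2^{-k}D_t)$. Then $E(u)=\sum_{k,\pm}E(\psi_k^\pm u)$. The convolution kernel of $\psi_k^\pm$ decays rapidly on the scale $2^{-k}$, so \eqref{admissible} gives
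\[
\norm{\Ob\psi_k^\pm u}_I\le\norm{\psi_k^\pm(1_{(0,T)}\Ob u)}_\R+C2^{-k}E(u)^{1/2},\qquad k\ge0.
\]
By Lemma \ref{lem_band} and Plancherel's theorem, for all large $k_0$,
\[
\sum_{k\ge k_0,\,\pm}E(\psi_k^\pm u)\le C\norm{\Ob u}_{(0,T)}^2+C4^{-k_0}E(u).
\]
We fix $k_0$ so that the last term is at most $E(u)/2$. The terms with $k<k_0$ involve only frequencies in a fixed compact subset of $\R\setminus\{0\}$, because all the domains lie in a fixed ball. For $\tau$ in such a set,
\[
\tau^2(|a|^2+|b|^2)\lesssim\int_0^T|ae^{i\tau t}+be^{-i\tau t}|^2\,dt.
\]
Expansion in eigenfunctions then bounds these terms by the last term in \eqref{relaxed}.
\end{proof}

\begin{theorem}\label{th_dist}
Suppose that (A) and (R) hold, and let $T>T_0$. There are $\varepsilon,C>0$ such that every wave $u$ in every domain $\Omega'\in\Nb_\varepsilon$, and in particular in $\Omega$, satisfies
\[
E(u)\le C\norm{\p_tu}^2_{L^2((0,T)\times(\omega\cap\Omega'))}.
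\]
\end{theorem}
\begin{proof}
Let $Z$ be the space of waves in $\Omega$ with $\norm{\Ob u}_{(0,T)}=0$. We show first that $Z=\{0\}$. By \eqref{relaxed} and Rellich's compactness theorem, $Z$ has finite dimension. In particular $\Ob\ne0$, so $\omega\cap\Omega\ne\emptyset$. Let $u\in Z$. Applying \eqref{relaxed}, with a time between $T_0$ and $T$, to the difference quotients of $u$ in $t$, we see that $\p_tu$ has finite energy. Hence $\p_t$ maps $Z$ to itself. If $Z\ne\{0\}$, it contains an eigenvector $e^{ikt}\varphi(x)$ of $\p_t$. Then $\varphi$ is a Dirichlet eigenfunction vanishing on $\omega\cap\Omega$. This contradicts unique continuation for elliptic equations with Lipschitz coefficients \cite[Theorem 17.2.6]{H3}.

Suppose now that the theorem fails. Then there are $\varepsilon_j\to0$ and waves $u_j$ in domains $\Omega_j\in\Nb_{\varepsilon_j}$ with $E(u_j)=1$ and $\norm{\Ob u_j}_{(0,T)}\to0$. A subsequence converges weakly in $H^1_{\mathrm{loc}}(\R^{1+n})$, and strongly in $L^2_{\mathrm{loc}}(\R^{1+n})$, to a function $u$ of bounded energy. The limit solves $\Box u=0$ in $\R\times\Omega$ and vanishes outside $\R\times\overline\Omega$. As $\Omega$ is $C^1$, it takes values in $H_0^1(\Omega)$, and so it is a wave in $\Omega$. By weak convergence $u\in Z$. On the other hand \eqref{relaxed} gives $u\ne0$, a contradiction.
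\end{proof}

\subsection{Polyhedral approximations}

Suppose for a moment that $\Omega$ is smooth. Consider the usual fitted polyhedra $\Omega_h$, whose faces are shape regular simplices of diameter at most $h$, have their vertices on $\p\Omega$, and project to a partition of $\p\Omega$. Then
\[
\p\Omega_h=\{x+d_h(x)\nu(x):x\in\p\Omega\},\qquad|d_h|\lesssim h^2,\quad|\nabla d_h|\lesssim h.
\]
Extending $d_h\nu$ to $\R^n$ shows that $\Omega_h\in\Nb_{Ch}$. Theorem \ref{th_dist} and the two corollaries below therefore apply to $\Omega_h$ for all small $h$.

The first corollary is an estimate of the type used in \cite{BFMO}, where it is applied to finite element functions on a spacetime mesh.

\begin{corollary}\label{cor_inhom}
In the setting of Theorem \ref{th_dist}, write $M'=(0,T)\times\Omega'$. If $\phi\in H^1(M')$ vanishes on $(0,T)\times\p\Omega'$, then
\[
\norm\phi_{L^2(M')}\lesssim\norm\phi_{L^2((0,T)\times(\omega\cap\Omega'))}+\norm{\Box\phi}_{H^{-1}(M')}.
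\]
\end{corollary}
\begin{proof}
As in \cite[Appendix A]{BFMO}, we write $\Box\phi=\p_tf_0+f_1$, where the norms of $f_0$ in $L^2(M')$ and of $f_1$ in $L^2(0,T;H^{-1}(\Omega'))$ are bounded by $C\norm{\Box\phi}_{H^{-1}(M')}$. Let $v_i$ solve $\Box v_i=f_i$ with zero initial and boundary data, and put $v=\p_tv_0+v_1$. Expansion in eigenfunctions gives $\norm v_{L^2(M')}\lesssim\norm{\Box\phi}_{H^{-1}(M')}$. Each coefficient of $\phi-v$ in this expansion solves the homogeneous equation on $(0,T)$. Hence $\phi-v=\p_tu$ for a wave $u$, and we apply Theorem \ref{th_dist} to $u$.
\end{proof}

Let $\chi:(0,T)\times\R^n\to[0,1]$ be measurable and equal to one on $I\times\omega$, where $I\subset(0,T)$ is an interval longer than $T_0$. The Hilbert Uniqueness Method in $\Omega'$ seeks a wave $w$ such that, with $\phi=\p_tw$, the problem
\begin{align}\label{hum}
\begin{cases}
\Box u=\chi\phi\quad\text{in }(0,T)\times\Omega',\\
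u=0\quad\text{on }(0,T)\times\p\Omega',\\
(u,\p_tu)|_{t=0}=U_0,\quad(u,\p_tu)|_{t=T}=0,
\end{cases}
\end{align}
has a solution of finite energy. Then $\phi$ is the control of minimal norm in $L^2(\chi\,dt\,dx)$, which is the one approximated in \cite{BFMO}.

\begin{corollary}\label{cor_conv}
Suppose that (A) and (R) hold. Let $\Omega_j\in\Nb_{\varepsilon_j}$ with $\varepsilon_j\to0$. Let $U_0^j\in H_0^1(\Omega_j)\times L^2(\Omega_j)$ converge to $U_0\in H_0^1(\Omega)\times L^2(\Omega)$ in $H^1(\R^n)\times L^2(\R^n)$. Then \eqref{hum} has a unique solution $\phi$ for $(\Omega,U_0)$, it has a unique solution $\phi_j$ for $(\Omega_j,U_0^j)$ when $j$ is large, and
\[
\norm{\chi^{1/2}(\phi_j-\phi)}_{L^2((0,T)\times\R^n)}\to0.
\]
\end{corollary}
\begin{proof}
Write $e(U_0,v)$ for the energy inner product of $U_0$ with the initial state of a wave $v$. By the energy identity, \eqref{hum} is equivalent to
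\[
(\chi\p_tw,\p_tv)_{L^2((0,T)\times\Omega')}=-e(U_0,v)\quad\text{for all waves $v$ in }\Omega'.
\]
Theorem \ref{th_dist} and the Lax--Milgram lemma give unique solutions $w$ and $w_j$, with $E(w_j)$ bounded. The controlled states $u_j$ then have bounded energy too. As in the proof of Theorem \ref{th_dist}, any weak limit of $(u_j,w_j)$ solves \eqref{hum} in $\Omega$, and the states at each time converge weakly. By uniqueness, $w_j$ converges weakly to $w$. Finally,
\[
\norm{\chi^{1/2}\phi_j}_{L^2}^2=-e(U_0^j,w_j)\to-e(U_0,w)=\norm{\chi^{1/2}\phi}_{L^2}^2,
\]
so the convergence is strong.
\end{proof}

\begin{remark}\label{rem_stairs}
In Theorem \ref{th_dist} it is not enough that the perturbed domains be uniformly Lipschitz and close to $\Omega$ in the Hausdorff distance. Let $\Box=\p_t^2-\Delta$, let $\Omega$ be the unit disc and let $\omega=\{x_1<1/2\}$. Put $x_*=(2,0)$. Outside $\omega$ we have $|x-x_*|\le\sqrt3$ in $\overline\Omega$ and $(x-x_*)\cdot\nu\le0$ on $\p\Omega$. Along a ray that avoids $\omega$, the quantity $(x-x_*)\cdot\dot x$ thus increases at least at unit rate. Hence (A) holds with $T_0=4$.

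Let $\Omega'$ be the staircase domain formed by those squares of a fine Cartesian grid that lie in the disc. Near $x_1=3/4$ it contains a column $I\times(-b,b)$ whose horizontal sides are on $\p\Omega'$. For nonzero $\psi\in C_0^\infty(I)$ and $2kb\in\pi\mathbb N$, the function
\[
u=e^{ikt}\psi(x_1)\sin(k(x_2+b))
\]
vanishes on $\p\Omega'$ and in $\omega$. Its energy is of order $k^2$, while $\Box u$ is bounded as $k\to\infty$. So \eqref{obs_intro} fails in $\Omega'$ for every $T$.
\end{remark}

\section{Boundary control}

We now take $\Ob u=1_\omega\p_\nu u$, and write $\norm{\Ob u}_I$ for its norm in $L^2(I\times\p\Omega')$. This operator also commutes with translations in time, and it satisfies \eqref{admissible} by \eqref{hidden}.

\begin{theorem}\label{th_bd}
Suppose that (A') and (R) hold, and let $T>T_0$. There are $\varepsilon,C>0$ such that every wave $u$ in every domain $\Omega'\in\Nb_\varepsilon$, and in particular in $\Omega$, satisfies
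\[
E(u)\le C\norm{\p_\nu u}^2_{L^2((0,T)\times(\omega\cap\p\Omega'))}.
\]
\end{theorem}
\begin{proof}
We check the steps of the previous section in which the form of $\Ob$ was used.

In the proof of Lemma \ref{lem_band} we now have $g\to0$ in $L^2(\Gamma_j\cap(I\times\omega))$. By \eqref{schur} and \eqref{def_measures}, $\eta$ vanishes over $I\times\omega$, so this set is disjoint from $S^\p$. The ray given by Theorem \ref{th_prop} receives no impulse in $\omega$, contrary to (A'). Lemma \ref{lem_relaxed} then follows without change.

In the proof of Theorem \ref{th_dist}, the finite dimension of $Z$ now gives $\omega\cap\p\Omega\ne\emptyset$. Let $B\subset\omega$ be a ball centred on $\p\Omega$. If $e^{ikt}\varphi\in Z$, then by \eqref{hidden} the zero extension of $\varphi$ solves the eigenvalue equation in the connected set $\Omega\cup B$. It vanishes in $B\setminus\overline\Omega$, and hence everywhere. Thus $Z=\{0\}$.

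Finally, let $u$ be the weak limit of waves $u_j$ with $\norm{\Ob u_j}_{(0,T)}\to0$. The distributions $\Box u_j=\p_\nu u_j\,dS$ tend to zero in $(0,T)\times\omega$. Therefore $\Box u=\p_\nu u\,dS$ vanishes there, that is, $u\in Z$.
\end{proof}

By duality \cite{Lions}, every state in $L^2(\Omega')\times H^{-1}(\Omega')$ can then be driven to rest in time $T$ by Dirichlet data in $L^2((0,T)\times(\omega\cap\p\Omega'))$, the solution being defined by transposition. The cost of the control is bounded uniformly for $\Omega'\in\Nb_\varepsilon$, and in particular for the polyhedra $\Omega_h$.

\section{Conclusion}

The geometric control condition implies controllability without any assumption on the curvature of the boundary, and the cost of the control is stable under small Lipschitz deformations of the domain. For finite element methods this means that the sharp geometric condition survives when a smooth domain is replaced by a fitted polyhedron. By Remark \ref{rem_stairs} it need not survive when the domain is replaced by a staircase.

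Several questions are not settled here. We do not know if (R) can be dropped. For all $C^1$ domains it would suffice to prove Lemma \ref{lem_elliptic} without it. When generalized rays can branch, we do not claim that (A) or (A') is necessary. Polyhedra are covered only when they are close, in the sense of \eqref{def_N}, to a domain satisfying our assumptions. Finally, the estimates concern the continuous equation in $\Omega_h$, and we have not derived convergence rates for a fully discrete scheme.

\appendix

\section{The normal derivative}\label{app_cont}

The following is the usual hidden regularity estimate. We recall why its constant is uniform.

\begin{lemma}\label{lem_hidden}
For small $\varepsilon$, all waves in all domains $\Omega'\in\Nb_\varepsilon$ satisfy \eqref{hidden}.
\end{lemma}
\begin{proof}
By (G) there is a smooth vector field $Y$ such that $Y\cdot\nu\ge1/2$ almost everywhere on $\p\Omega'$, for all $\Omega'\in\Nb_\varepsilon$. Here $\nu$ denotes the outward normal of the domain in question. The standard smoothing of a Lipschitz boundary, see \cite[Theorem 1.12]{Verchota}, gives smooth domains $\Omega^k$ that exhaust $\Omega'$, satisfy $Y\cdot\nu\ge1/4$, and have surface measures converging weakly to that of $\p\Omega'$.

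Let $u$ have Cauchy data in $C_0^\infty(\Omega')$, and let $u^k$ be the wave in $\Omega^k$ with the same data. Then $\Box u^k=\p_\nu u^k\,dS$. The multiplier $Y\cdot\nabla\bar u^k$, used as in \cite{LLT}, bounds $\p_\nu u^k$ in $L^2((t,t+1)\times\p\Omega^k)$ by $CE(u)^{1/2}$. The constant depends only on $Y$ and the coefficients. Since $u^k$ converges weakly to $u$,
\[
|\pair{\Box u,\psi}|\le CE(u)^{1/2}\norm\psi_{L^2((t,t+1)\times\p\Omega')},\qquad\psi\in C_0^\infty((t,t+1)\times\R^n).
\]
Thus $\Box u$ has an $L^2$ density with respect to $dS$, and by Green's formula this density is the weak conormal derivative of $u$. General data follow by density.
\end{proof}

\section{Generalized rays in smooth domains}\label{app_rays}

Let $\Omega$, $\kappa$ and $A$ be smooth. We verify that every solution of \eqref{ray} is a generalized bicharacteristic in the sense of \cite[Definition 24.3.7]{H3}, parametrized by time. Consequently the classical geometric control condition implies (A).

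The form of \eqref{ray} is preserved by smooth changes of coordinates. In boundary normal coordinates $\Omega=\{x_n>0\}$ and $2q=\xi_n^2+1-r(x,\xi')$. The variables $x$ and $\xi'$ are then Lipschitz and obey Hamilton's equations, while
\[
\xi_n^2=r,\qquad\dot x_n=\xi_n,\qquad\dot\xi_n\ge\tfrac12\p_{x_n}r,\qquad\dot r=\xi_n\p_{x_n}r.
\]
Suppose that $x_n(t_0)=0$. If $r>0$ at $t_0$, the constraint $x_n\ge0$ forces an isolated transversal reflection. If $r=0$ at $t_0$, then $\xi_n$ is continuous at $t_0$, and there are three cases.
\begin{itemize}
\item If $\p_{x_n}r>0$, then $x_n$ is strictly convex near $t_0$. The contact is isolated and $\lambda$ has no atom at $t_0$, so the ray follows $H_p$.
\item If $\p_{x_n}r=0$, the equation for $r=\xi_n^2$ gives $\xi_n=o(|t-t_0|)$. The ray is tangent to the gliding vector field at $t_0$.
\item If $\p_{x_n}r<0$, the function $r_0=r(x',0,\xi')$ satisfies $\xi_n^2+x_n\lesssim r_0$ and $|\dot r_0|\lesssim x_n$ near $t_0$. Gr\"onwall's lemma gives $x_n=\xi_n=0$ near $t_0$, so the ray glides.
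\end{itemize}
These are the requirements of the definition.

A ray that receives no impulse near $t_0$ coincides there with a free bicharacteristic, which therefore stays in $\overline\Omega$ near $t_0$. This cannot happen at a nondiffractive point. Hence the boundary condition of \cite{BLR} implies (A').

\end{document}
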